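# Physical rigidity for rigid automorphic data with arbitrary ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over the complex numbers, the Hecke eigenvalue of a generic rigid automorphic datum is determined by its formal types and a degree invariant. There is no restriction on the depth or the shape of the level groups. This is deduced from a local-global principle for Hecke eigensheaves with irregular singularities. The main new ingredient is a weak approximation theorem for oper structures on an arbitrary connection.

## 1. Introduction

### 1.1. The goal

Let $X$ be a smooth connected projective curve over $\mathbb C$, let $S\subset X$ be finite and nonempty, and put $U=X-S$. Let $G$ be almost simple and simply connected, so that $\widehat G$ is adjoint. The *formal type* of a $\widehat G$-connection on $U$ at $x\in S$ is its restriction to the formal punctured disc at $x$. The connection is *physically rigid* if its formal types determine it up to isomorphism.

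Yun [Y] introduced rigid automorphic data and constructed their Hecke eigenvalues. He expects that the eigenvalue of a strongly rigid datum is physically rigid [Y, §1.3.1]. For $\mathrm{GL}_n$, Katz [Ka] proves physical rigidity by computing the Euler characteristic of $\sigma^\vee\otimes\sigma'$. This argument has no counterpart for general groups. To use the uniqueness of the automorphic object instead, one has to show that every competitor $\sigma'$ is automorphic *with the given level structure*. Our goal is to prove this.

### 1.2. Earlier work

Zhu [Z] computed the eigenvalue of the Kloosterman datum by localizing Kac–Moody modules. Physical rigidity was then proved for the Frenkel–Gross connection by Yi [Yi] and for $\theta$-connections by Chen and Yi [CY]. See Xu and Yi [XY] for arithmetic applications. These works depend on the explicit form of the connections.

The closest general result is due to Færgeman [Fa, Theorem 1.4.4.1]. He treats tame data given by parabolic subgroups, and irreducible competitors, using some results announced there as forthcoming. Following Færgeman and Raskin [FR], he chooses an oper structure on $\sigma'$, localizes, and proves non-vanishing through a Whittaker coefficient. We take this strategy from them.

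For arbitrary level groups a new difficulty appears: the oper must have a prescribed form near $S$. Oper structures exist on the punctured disc by Frenkel and Zhu [FZ]. They exist generically on $X$ for irreducible connections by Arinkin [A], and for classical groups by [BKS]. These theorems give no control near $S$.

### 1.3. Main results

**1.3.1. Physical rigidity.** An automorphic datum consists of groups $K_x\subset G(F_x)$ with character D-modules $\mathcal K_x$, for $x\in S$. Let $Z_0$ be the group of central elements of $G$ lying in every $K_x$. The words *rigid* and *generic* are defined in §2.1 and §2.3. The second means that the local Whittaker averages of the automorphic sheaf are nonzero. Two connections with identified formal types have a relative degree $d(\sigma,\sigma')\in\pi_1(\widehat G)$, which is a character of the center of $G$.

**Theorem A.** *Let $\sigma$ be the eigenvalue of a generic rigid automorphic datum. Let $\sigma'$ be any $\widehat G$-connection on $U$ whose formal types are identified with those of $\sigma$. If $d(\sigma,\sigma')$ is trivial on $Z_0$, then $\sigma'\cong\sigma$. In particular, $\sigma$ is physically rigid when $Z_0=1$.*

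We have $Z_0=1$ if some $K_x$ is pro-unipotent, or if $G$ has type $G_2$, $F_4$ or $E_8$. In general the degree condition is needed. For example, three general semisimple classes in $\mathrm{PGL}_2$ give two local systems, according to the sign of the product of their lifts to $\mathrm{SL}_2$.

**1.3.2. A local-global principle.** The next result does not assume rigidity.

**Theorem B.** *For each $x\in S$, let $M_x$ be a finitely generated generic Kac–Moody module of critical level and of type $(K_x,\mathcal K_x)$, whose central character is an oper $o_x$. Let $\sigma'$ be any $\widehat G$-connection on $U$ whose formal type at each $x$ underlies $o_x$. Then, over a dense open subset of $U$, $\sigma'$ is the eigenvalue of a nonzero $(K_S,\mathcal K_S)$-equivariant Hecke eigensheaf.*

**1.3.3. Weak approximation.** Both theorems rest on a statement about connections alone.

**Theorem C.** *Let $\sigma$ be any $\widehat G$-connection on $U$. For each $x\in S$ fix an oper $o_x$ on the punctured disc and an isomorphism of connections $\iota_x:\sigma|_{F_x}\cong o_x$. Then for every $N$ there are a finite set $Y\subset U$, an oper $o$ on $U-Y$, and an isomorphism of connections $\iota:\sigma|_{U-Y}\cong o$ with the following property. In canonical forms at each $x\in S$, we have $o\equiv o_x$ and $\iota\iota_x^{-1}\equiv1$ modulo $t^N$.*

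**1.3.4. The method.** A connection close to a general Higgs field has the required oper structure, because for Higgs fields the problem is weak approximation on a torus. A fixed connection is not close to such a Higgs field. We show that the Zariski closure of its gauge orbit nevertheless contains connections that are. To do so we interpolate the gauge transformations $((t-\epsilon)/t)^\lambda$ in the cocharacter $\lambda$, and then apply differential Galois theory. These are Schlesinger transformations, as in Jimbo and Miwa [JM].

For Theorem B we prove two more facts. The central character of a generic module can be moved slightly, and the localization of generic modules along a global oper is never zero. The second fact uses Raskin's affine Skryabin theorem [R].

**1.3.5. What is not proved.** Yun's expectation is stated over finite fields, and we prove its de Rham form. We also assume genericity. We expect it to hold for all rigid data but do not prove this. It is verified for the generalized Kloosterman data in §5.3.

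## 2. Rigidity for automorphic data

This section contains the definitions and the results that we quote. We write $F_x=\mathbb C((t))$ for the local field at $x$, and $G_n\subset G(\mathbb C[[t]])$ for the $n$-th congruence subgroup.

### 2.1. Automorphic data

For $x\in S$, let $K_x$ be a connected subgroup of finite codimension in a parahoric subgroup of $G(F_x)$. Let $\mathcal K_x$ be a multiplicative rank one D-module pulled back from a finite-dimensional quotient of $K_x$. Let $\mathrm{Bun}^{\infty S}$ classify $G$-bundles trivialized on the formal discs at $S$. We write $\mathcal D$ for the derived category of $(K_S,\mathcal K_S)$-equivariant D-modules on it.

The action of $Z_0$ decomposes $\mathcal D$ into blocks $\mathcal D_\Omega$. They are indexed by the secondary central characters of [Y, §2.6.4], which form a torsor under the character group of $Z_0$. Hecke eigensheaves are allowed to be complexes.

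**2.1.1. Definition.** The datum $(K_S,\mathcal K_S,\Omega)$ is *rigid* if:

1. $\mathrm{Bun}_G(K_S)$ has an open point with finite automorphism group;
2. every object of $\mathcal D_\Omega$ is a direct sum of shifts of one irreducible D-module $\mathcal A$, and $\mathcal A$ is a Hecke eigensheaf on $U$.

These are the de Rham forms of the properties that [Y, §4.4] derives from the uniqueness of the relevant point. We denote the eigenvalue of $\mathcal A$ by $\sigma$.

**2.1.2. Lemma.** *Suppose the datum is rigid. If a nonzero object of $\mathcal D_\Omega$ has eigenvalue $\sigma'$ over a dense open subset of $U$, then $\sigma'\cong\sigma$.*

*Proof.* Write the object as $C\otimes\mathcal A$, and let $H$ be a nonzero cohomology group of the complex $C$. We obtain horizontal isomorphisms $H\otimes\sigma_V\cong H\otimes\sigma'_V$ for $V\in\mathrm{Rep}(\widehat G)$, compatible with tensor products and symmetry. Their coefficients generate a nonzero commutative subalgebra $R\subset\mathrm{End}(H)$. They define an $R$-point of the scheme of horizontal isomorphisms $\sigma\to\sigma'$. This scheme has finite type, so it has a $\mathbb C$-point. Finally, a horizontal isomorphism extends across nonsingular points. ∎

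**2.1.3. The relative degree.** Suppose the formal types of $\sigma$ and $\sigma'$ are identified. Extend the two bundles to $X$ by corresponding lattices. The difference of their degrees is $d(\sigma,\sigma')\in\pi_1(\widehat G)$.

### 2.2. Opers and localization

Let $\mathfrak h=\mathrm{Lie}\,\widehat G=\bigoplus\mathfrak h_i$ be graded by height, and let $\widehat B$ be the Borel subgroup with Lie algebra $\mathfrak h^{\ge0}$. Let $(f,2\rho,e)$ be a principal triple. Let $p_i$ be a basis of $\mathfrak c=\ker(\mathrm{ad}\,e)$ with $p_i$ of height $d_i-1$.

A $\widehat B$-reduction of a connection is *transversal* if the connection form takes values in $\mathfrak h^{\ge-1}$. It is an *oper* where, in addition, no component along a negative simple root vanishes. Every oper over $F_x$ has a unique canonical form
$$d+(f+w)\,dt,\qquad w=\sum w_ip_i\in\mathfrak c((t)).$$
Let $\mathrm{Op}_x$ be the space of these. Let $\mathrm{Op}_x^{\le n}$ be the subspace where $w_i\in t^{-nd_i}\mathbb C[[t]]$.

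A *module* means a smooth module over the affine algebra of $\mathfrak g$ at the critical level. It has *type* $(K_x,\mathcal K_x)$ if it is $(K_x,\mathcal K_x)$-equivariant. The finitely generated modules of this type are the quotients of the modules $\mathrm{Ind}\,W$. Here $W$ is a finite-dimensional representation of $K_x$, twisted by $\mathcal K_x$ and by the critical extension.

**2.2.1. The center** ([FF], [Fr], [BD]). The center $\mathfrak Z_x$ of the completed enveloping algebra $\widetilde U$ is the ring of functions on $\mathrm{Op}_x$. The series $w_i(t)$ is a field of PBW degree and conformal weight $d_i$. The symbols of these fields generate the invariant polynomials on $\mathfrak g$. The Poisson bracket obtained by varying the level is a nonzero multiple of the Drinfeld–Sokolov bracket. A $G_n$-invariant vector is killed by the ideal of $\mathrm{Op}_x^{\le n}$.

**2.2.2. Localization** ([BD]; for level structures see [Fr], [Z], [Fa]). Let $\Sigma\subset X$ be finite and nonempty, and let $M=\bigotimes_{x\in\Sigma}M_x$. The derived localization $\Delta(M)$ is a complex of D-modules on $\mathrm{Bun}^{\infty\Sigma}$. Its fiber at a bundle $E$ is the Lie algebra homology
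$$H_*(\mathfrak a_E,M),\qquad \mathfrak a_E=\Gamma(X-\Sigma,\mathrm{ad}\,E).$$
The functor $\Delta$ is equivariant for the loop groups at $\Sigma$. The centers act on it through the ring $\mathfrak B$ of functions on $\mathrm{Op}(X-\Sigma)$. Over $X-\Sigma$ the Hecke functors satisfy
$$H_V\Delta(M)\cong\Delta(M)\otimes_{\mathfrak B}\mathcal V,$$
compatibly with tensor products, where $\mathcal V$ is associated with $V$ and the universal oper. The same holds for $G^{\rm ad}$-bundles.

Suppose the central characters of the $M_x$ are the restrictions of some $o\in\mathrm{Op}(X-\Sigma)$. Then $\Delta(M)$ is a Hecke eigensheaf with eigenvalue $o$. Indeed, choose a continuous affine retraction $r:\prod\mathrm{Op}_x\to\mathrm{Op}(X-\Sigma)$. The right side above is then $\Delta(M\otimes_{\mathfrak Z}r^*\mathcal V)=\Delta(M)\boxtimes o_V$.

### 2.3. Genericity

Let $N_G\subset G$ be a maximal unipotent subgroup. For $n\ge1$ let
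$$J_n=\{g\in G(\mathbb C[[t]]):g\bmod t^n\in N_G\}.$$
Let $\psi$ be the character of $J_n$ given by the sum of the coefficients of $t^{n-1}$ in the simple root coordinates. Conjugation by $t^{-n\rho^\vee}$ carries $J_n$ to the adolescent Whittaker group of [R].

A *Whittaker pair* $(J,\psi)$ is a $G^{\rm ad}(F_x)$-conjugate of some $(J_n,\psi)$. Write $\mathrm{Av}_J$ for $*$-averaging with respect to it. On $G_m$-integrable modules with $m$ large, $\mathrm{Av}_J$ has finite amplitude. There it is the derived functor of taking the largest $(J,\psi)$-integrable submodule. It preserves central characters and commutes with $\Delta$.

**2.3.1. Definition.** A module $M$, integrable for some $G_m$, is *generic* if $\mathrm{Av}_JM\ne0$ for some Whittaker pair. A rigid datum is *generic* if at each $x\in S$ there is a Whittaker pair with $\mathrm{Av}_J\mathcal A\ne0$.

**2.3.2. The affine Skryabin theorem** ([R, Theorems 2.7.1, 5.1.1, 7.2.1]). A shift of the Drinfeld–Sokolov functor is an exact, fully faithful, $\mathfrak Z_x$-linear functor from $(J,\psi)$-integrable modules to $\mathfrak Z_x$-modules. Consequently, of two nonzero $(J,\psi)$-integrable modules with the same central character, each is a summand of a direct sum of copies of the other.

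The Drinfeld–Sokolov functor factors through Whittaker coinvariants. So a $G_m$-integrable module with nonzero Drinfeld–Sokolov reduction is generic.

**2.3.3. Weyl modules** ([FG2]). An oper over $F_y$ with trivial underlying connection lies in a scheme $\mathrm{Op}^\lambda$, for a dominant weight $\lambda$ of $G$. Its nonsingular lattice differs from the oper lattice by $t^\lambda$. The Weyl module $\mathbb V^\lambda$ is free over $\mathcal O(\mathrm{Op}^\lambda)$, and its Drinfeld–Sokolov reduction is $\mathcal O(\mathrm{Op}^\lambda)$. Hence its quotient $\mathbb V^\lambda(o)$ is generic for every $o\in\mathrm{Op}^\lambda$.

## 3. Weak approximation for opers

In this section we prove Theorem C. In §3.1 we reduce it to finding a good point in the closure of a gauge orbit. In §3.2–§3.3 we show that this closure is large. The good point is found in §3.4.

### 3.1. Marked connections

**3.1.1. Lemma.** *Let $\nabla$ be a connection on the trivial $\widehat G$-bundle over $\mathbb C((t))$. There is a constant $c$ such that the following hold for all large $n$.*

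1. *Each element of $t^n\mathfrak h[[t]]dt$ equals $\nabla\eta$ for a unique $\eta\in t^{n-c}\mathfrak h[[t]]$.*
2. *Over any $\mathbb C$-algebra, a connection congruent to $\nabla$ modulo $t^n$ is carried to $\nabla$ by a unique gauge transformation congruent to $1$ modulo $t^{n-c}$.*

*The same bounds hold for all connections sufficiently close to $\nabla$.*

*Proof.* Part (1) makes sense for any linear connection. Its validity does not depend on the lattice, is stable under extensions, and can be checked on a ramified cover. It is clear in rank one, so it follows from the Levelt–Turrittin theorem.

For (2), use (1) to cancel the error to first order. This replaces an error of order $n$ by one of order at least $2n-c'$, with $c'$ fixed. So the iteration converges. Uniqueness holds because the logarithm of an automorphism close to $1$ is horizontal. The last assertion follows from (2). ∎

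**3.1.2. Markings.** A *model* at a point $p\in X$ is a connection
$$\nabla_p=d+t^{-a}(f+b)\,dt,\qquad a=a_p\ge1,\quad b\in\mathfrak h^{\ge0}[[t]].$$
For large $a$, the gauge transformation $t^{a\rho}$ turns $o_x$ into a model. We fix these models for $x\in S$. For a set $P$ of points with models, put $D_P=\sum a_p\,p$.

A *marking* of a connection $(E,\nabla)$ at $p$ is a trivialization of $E$ on the formal disc in which $\nabla=\nabla_p$. Suppose given a trivialization modulo $t^n$ in which $\nabla\equiv\nabla_p$ modulo $t^{n-a}$, with $n$ large. By Lemma 3.1.1 it determines a marking that agrees with it modulo $t^{n-a-c}$, and this construction works in families. Thus markings form a retract of a scheme of finite type. The moduli stacks below are therefore algebraic and locally of finite type. The $\iota_x$ extend $\sigma$ to a connection on $X$ marked at $S$.

Fix distinct points $q_1,\dots,q_m\in U$. The number $m$ will be chosen in §3.4. Let $\mathcal M$ classify a point $q'\in U^m$ together with a connection marked at $S$ whose poles are bounded by
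$$D=D_S+\sum_j(q_j+q_j').$$
Call a point of $\mathcal M$ an *orbit point* if its connection is generically isomorphic to $\sigma$, compatibly with the markings. Let $\mathcal Z\subset\mathcal M$ be the reduced closure of the set of orbit points.

**3.1.3. Good points.** Fix $N$. A $\widehat B$-reduction $F$ of $E$ is *admissible* if it is transversal and agrees with the standard reduction modulo $t^N$ at each $x\in S$. Its deformations are governed by the following complex in degrees $0$ and $1$, with differential induced by $\nabla$:
$$T_F^\bullet=\big[(\mathfrak h/\mathfrak h^{\ge0})_F(-NS)\longrightarrow(\mathfrak h/\mathfrak h^{\ge-1})_F\otimes\omega_X(D-NS)\big].$$
A point of $\mathcal M$ is *good* if it has an admissible reduction with $\mathbb H^1(X,T_F^\bullet)=0$. The obstruction to extending $F$ along a deformation of the connection lies in this group. So the good points are the image of a smooth morphism, and they form an open set.

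**3.1.4. Proposition.** *For suitable $q_1,\dots,q_m$, the stack $\mathcal Z$ contains a good point.*

This implies Theorem C. By openness, some orbit point is good. Hence $\sigma$ has a rational transversal reduction that is standard modulo $t^N$ at $S$. Its components along the negative simple roots are nonzero near $S$, so it is an oper outside a finite set. Reduction to canonical form is $t$-adically continuous. Taking $N$ larger gives the required congruences.

### 3.2. Creating pairs of poles

Choose disjoint coordinate discs $\{|t|<1\}\subset U$ centered at the $q_j$, with horizontal trivializations of $\sigma$ on them. Let $|\epsilon_j|<1/2$ and $\xi_j\in\mathfrak h$, and let $q'_j$ be the point $t=\epsilon_j$. On the $j$-th disc take the trivial bundle with connection
$$d+\xi_j\Big(\frac{dt}{t}-\frac{dt}{t-\epsilon_j}\Big).$$
On the annulus $1/2<|t|<1$ it has the single-valued horizontal frame
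$$\exp\big(\xi_j\log(1-\epsilon_j/t)\big).\tag{3.1}$$
Use this frame to glue it to $\sigma$. We obtain a holomorphic family $\Phi(\epsilon,\xi)$ of points of $\mathcal M$.

**3.2.1. Lemma.** *The family $\Phi$ lies in $\mathcal Z$.*

*Proof.* Suppose each $\xi_j$ is the derivative of a cocharacter. Then (3.1) is a rational function of $t$, so $\Phi(\epsilon,\xi)$ is an orbit point for all $\epsilon$. Such $\xi$ are Zariski dense in $\mathfrak h^m$.

Modulo $(\epsilon)^k$, the expression (3.1) is a polynomial in $\xi_j$ and $t^{-1}$. So the restriction of $\Phi$ to this infinitesimal neighborhood of $\epsilon=0$ comes from an algebraic morphism
$$\mathrm{Spec}\ \mathcal O(\mathfrak h^m)[\epsilon]/(\epsilon)^k\longrightarrow\mathcal M.$$
The pullback of the ideal of $\mathcal Z$ vanishes after specialization at a dense set of $\xi$, so it is zero. Hence the analytic pullback of this ideal vanishes to infinite order along $\epsilon=0$. It therefore vanishes identically. ∎

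**3.2.2. The connection $\tau$.** Fix $\epsilon_1,\epsilon_2\ne0$. Fix regular semisimple $\xi_1,\xi_2$ such that the monodromies around $q_1$ and $q_2$ generate a Zariski dense subgroup of $\widehat G$. A very general choice will do. Set $\xi_j=0$ for $j\ge3$, and call the resulting connection $\tau=(E,\nabla_\tau)$. It does not depend on $m$, and its differential Galois group is $\widehat G$.

Put $P=S\cup\{q_1,q_1',q_2,q_2'\}$. Near each of the four new points, $\tau$ is holomorphically isomorphic to $d\pm\xi_j\,dt/t$. Every regular element is conjugate into $f+\mathfrak c$. So we may choose models with $a_p=1$ at these points and regard $\tau$ as marked at $P$.

### 3.3. Density

From now on $j$ runs over $3,\dots,m$. Let $\mathcal N$ classify the following data:

- distinct points $q_j'$ outside $P\cup\{q_3,\dots,q_m\}$;
- a connection marked at $P$, with at most simple poles at the $q_j$ and $q'_j$;
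- isomorphisms $\varphi_j$ from the fiber at $q_j$ to the fiber at $q_j'$ such that $\mathrm{Res}_{q_j'}=-\varphi_j(\mathrm{Res}_{q_j})$.

Markings leave no automorphisms, so $\mathcal N$ is an algebraic space. It maps to $\mathcal M$. Let $\mathcal Z'\subset\mathcal N$ be the preimage of $\mathcal Z$. Let $\mathcal N_0\subset\mathcal N$ be the smooth irreducible variety of points $(q',\tau,\varphi)$.

**3.3.1. Proposition.** *$\mathcal Z'$ contains a neighborhood of $\mathcal N_0$ in $\mathcal N$.*

*Proof.* We first put coordinates on the normal spaces to $\mathcal N_0$. Choose forms $v_1,\dots,v_s$ representing a basis of $H^1_{\rm dR}(X-P,\mathrm{ad}\,\tau)$. A normal vector is a first order deformation of the marked connection $\tau$, with residues $(\xi_j,-\varphi_j\xi_j)$.

The underlying deformation of the bundle is trivialized on the formal discs at $P$. By Serre duality it pairs with $v_i$ to give a number $\ell_i$. The deformations with all $\xi_j=0$ form the compactly supported de Rham cohomology $H^1_c(X-P,\mathrm{ad}\,\tau)$, and on this group the $\ell_i$ are coordinates by Poincaré duality. Thus $(\xi,\ell)$ embeds each normal space in $\mathfrak h^{m-2}\times\mathbb C^s$. Equivalently, these coordinates generate $I/I^2$, where $I$ is the ideal of $\mathcal N_0$.

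Next we exhibit arcs in $\mathcal Z'$. Fix $\epsilon_j\neq0$ and $\xi_j$, and form the family $\Phi$ with parameters $u\xi_j$ for $u\in\mathbb C$. Take $\varphi_j$ to be the identity in the trivialization over the disc. By Lemma 3.2.1 this is an arc in $\mathcal Z'$. At $u=0$ it lies in $\mathcal N_0$, and $\varphi_j$ is the parallel transport of $\tau$ from $q_j$ to $q_j'$. Its normal vector has residues $\xi_j$, and up to a fixed sign
$$\ell_i=\sum_j\frac1{2\pi\sqrt{-1}}\oint\log(1-\epsilon_j/t)\,\langle\xi_j,v_i\rangle=-\sum_j\int_{q_j}^{q_j'}\langle\xi_j,v_i\rangle.\tag{3.2}$$
Here $\xi_j$ is regarded as a horizontal section of $\mathrm{ad}\,\tau$.

We claim that these normal vectors are Zariski dense in $\mathcal N_0\times\mathfrak h^{m-2}\times\mathbb C^s$. The connection $\tau$ and the forms $v_i$ define a connection with structure group $\widehat G\ltimes\mathfrak h^s$. Its differential Galois group surjects onto $\widehat G$. Suppose it is not the whole group. Since $\mathfrak h$ is simple, some nonzero linear combination $v$ of the $v_i$ then defines an extension of $\mathcal O$ by $\mathrm{ad}\,\tau$ with Galois group $\widehat G$. This group is reductive, so the extension splits and $v$ is exact. That is a contradiction.

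Hence a horizontal section is Zariski dense in the total space of the $\widehat G\ltimes\mathfrak h^s$-bundle. In other words, for each $j$ there is no algebraic relation among $q_j'$, the parallel transport $\varphi_j$, and the $s$ integrals $\int_{q_j}^{q_j'}v_i\in\mathfrak h$. The parameters for different $j$ are independent, and the $\xi_j$ are arbitrary. The claim now follows from (3.2).

Let $h$ be an étale local function on $\mathcal N$ in the ideal of $\mathcal Z'$, and suppose $h\in I^k$. Modulo $I^{k+1}$, it is a homogeneous polynomial of degree $k$ in $(\xi,\ell)$, with coefficients functions on $\mathcal N_0$. Evaluating along the arcs shows that this polynomial vanishes on a dense set. So $h\in I^{k+1}$. By Krull's intersection theorem, $h=0$ near $\mathcal N_0$. ∎

### 3.4. Degeneration to a Higgs field

The use of $\hbar$-connections to produce opers goes back to [FZ], and the deformation of transversal reductions to [A].

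**3.4.1. A family through $\tau$.** Choose $n$ large enough for §3.1.2, with $n-a_p-c\ge N$ for all $p\in P$. Given $(q',\tau,\varphi)\in\mathcal N_0$, consider the forms
$$\theta\in H^0(X,\mathrm{ad}\,E\otimes\omega_X(D)),\qquad \mathrm{Res}_{q'_j}\theta=-\varphi_j(\mathrm{Res}_{q_j}\theta).$$
For $m$ large and $(q',\varphi)$ general, we can prescribe arbitrarily both the first $n$ Laurent coefficients of $\theta$ at every point of $P$ and its value at any one point $z\notin P$.

To see this, apply Serre duality on the nodal curve obtained by gluing $q_j$ to $q_j'$. An obstruction is a nonzero section $\gamma$ of $\mathrm{ad}\,E(nP-D_P+z)$ with $\gamma(q_j')=\varphi_j\gamma(q_j)$ for all $j$. If $z$ is one of the glued points, the pole at $z$ and that one condition are omitted. Each additional general condition lowers the dimension of the variety of pairs $(z,[\gamma])$. So this variety is empty for large $m$. Fix such $m$ and $(q',\varphi)$.

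For $\hbar\in\mathbb C$ put $b^\hbar=\hbar\,\mathrm{Ad}(\rho(\hbar))b$. This is polynomial in $\hbar$, and $b^0=0$. Let $\mathcal Q$ be the variety of pairs $(\hbar,\theta)$, with $\theta$ as above, such that at each $p\in P$
$$\hbar\nabla_\tau+\theta\equiv\hbar\,d+t^{-a}(f+b^\hbar)\,dt\pmod{t^{n-a}}.$$
It is an affine space bundle over the $\hbar$-line, so it is irreducible.

For $\hbar\ne0$, the constant gauge transformation $\rho(\hbar)^{-1}$ makes $\nabla_\tau+\theta/\hbar$ congruent to $\nabla_p$ modulo $t^{n-a}$. By §3.1.2 we obtain markings, and hence a morphism $\mathcal Q_{\hbar\ne0}\to\mathcal N$. These markings define the same standard reduction as those of $\tau$ modulo $t^N$. The point $(1,0)$ maps into $\mathcal N_0$. By Proposition 3.3.1 and irreducibility,
$$\mathcal Q_{\hbar\ne0}\ \text{ maps into }\ \mathcal Z.\tag{3.3}$$

Admissible reductions and the complex $T_F^\bullet$ make sense for the $\hbar$-connections $\hbar\nabla_\tau+\theta$, including $\hbar=0$.

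**3.4.2. Lemma.** *A general point $(0,\theta)\in\mathcal Q$ has an admissible reduction $F$ with $\mathbb H^1(X,T^\bullet_F)=0$.*

*Proof.* Transversal reductions for $\theta$ are the sections of the subscheme $\mathcal H\subset E/\widehat B$ defined by $\theta\in\mathfrak h^{\ge-1}$.

*Smoothness.* The value of $\theta$ at any point of $X-P$ is arbitrary. So a general $\theta$ is generically regular semisimple. By Bertini's theorem, $\mathcal H$ is also cut out transversally over $X-P$. Along any section of $\mathcal H$, the differential of the equations is then already surjective on the vertical tangent space.

At $p\in P$ the same surjectivity holds at the standard Borel, because $\mathrm{ad}\,f$ maps $\mathfrak h/\mathfrak h^{\ge0}$ onto $\mathfrak h/\mathfrak h^{\ge-1}$. By Hensel's lemma there is a formal section $F_p$ of $\mathcal H$ that is standard modulo $t^n$.

Let $F$ be any section congruent to the $F_p$ modulo $t^N$. The differential of $T_F^\bullet$ is then $\mathcal O_X$-linear and surjective. Its kernel is $\mathcal T(-NS)$, where $\mathcal T$ is the vertical tangent bundle of $\mathcal H$ along $F$. So we need such a section with $H^1(X,\mathcal T(-NS))=0$.

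*Existence of sections.* Let $\mathcal H^\circ$ be the part of the generic fiber where the oper condition holds. By Kostant's theorem [Ko], it is a torsor under the torus centralizing $\theta$. Write this torus as the quotient of a quasi-trivial torus $R$ by a subtorus. Tori have trivial $H^1$ over $\mathbb C(X)$ and over $\mathbb C((t))$. So there is a smooth map $R\to\mathcal H^\circ$ that is surjective on points over every local field. The variety $R$ is open in an affine space $\mathbb A^k_{\mathbb C(X)}$. This is the usual proof of weak approximation for tori; compare [CG].

*Positivity.* Lift each $F_p$ to $R$. Let $g$ be the genus of $X$, and choose general points $z_0,\dots,z_g$. Choose a finite-dimensional affine subspace $L\subset\mathbb C(X)^k$ with two properties:

- its elements are sufficiently close to the chosen lifts at $P$;
- they are regular at the $z_i$, and evaluation maps $L$ onto $(\mathbb C^k)^{g+1}$.

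A dense open subset of $L$ gives a family of sections of $\mathcal H$ congruent to the $F_p$ modulo $t^N$. This family dominates $\prod_i\mathcal H^\circ_{z_i}$. For a general member $F$, the map
$$H^0(X,\mathcal T(-NS))\longrightarrow\bigoplus_i\mathcal T_{z_i}$$
is therefore surjective. So every line bundle quotient of $\mathcal T(-NS)$ has at least $g+1$ independent sections, and cannot embed in $\omega_X$. By Serre duality, $H^1(X,\mathcal T(-NS))=0$. ∎

*Proof of Proposition 3.1.4.* The reduction of Lemma 3.4.2 is unobstructed. It extends over an étale neighborhood of $(0,\theta)$ in $\mathcal Q$, and $\mathbb H^1$ remains zero nearby by semicontinuity. Hence some point of $\mathcal Q_{\hbar\ne0}$ maps to a good point of $\mathcal M$. By (3.3), that point lies in $\mathcal Z$. This also completes the proof of Theorem C. ∎

## 4. Localization of generic modules

In §4.1 we show that only finitely many coefficients of a central character matter. In §4.2–§4.3 we prove that the localization of generic modules does not vanish.

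### 4.1. Moving the central character

The derivations used below come from varying the level, as in [FF] and [FG1]. We integrate them on modules of bounded depth.

**4.1.1. Proposition.** *Let $M$ be a generic quotient of $\mathrm{Ind}\,W$ with central character $o\in\mathrm{Op}_x$. For every $o'$ sufficiently close to $o$ in the $t$-adic topology, $\mathrm{Ind}\,W$ has a generic quotient with central character $o'$.*

*Proof.* Let $(J,\psi)$ be a Whittaker pair with $\mathrm{Av}_JM\ne0$. Choose $n$ so large that:

- $G_n\subset K_x\cap\ker\psi$, and $G_n$ acts trivially on $W$;
- the Lie algebras of $K_x$ and $J$ lie in $t^{-n}\mathfrak g[[t]]$.

Let $\mathcal C_n$ be the category of $G_n$-integrable modules.

Give $\mathfrak gt^k$ degree $n-k$. Let $\widetilde U_{\le a}$ be the closed span of the products of degree at most $a$. Reordering a product does not raise its degree. So $\widetilde U_{\le-1}$ kills all $G_n$-invariant vectors. Likewise, each vector of a module in $\mathcal C_n$ is killed by $\widetilde U_{\le -a}$ for large $a$.

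For $\eta\in t^l\mathfrak h[[t]]$, let $z_\eta\in\mathfrak Z_x$ be the function $w\mapsto\mathrm{Res}\langle\eta,w\rangle dt$. By §2.2.1 it lies in $\widetilde U_{\le c_0-l}$, where $c_0$ depends only on $n$ and $G$. Lift it to an element $\tilde z_\eta$ at level $\kappa$ by the same normally ordered formula, and put
$$\delta_\eta=\lim_{\kappa\to\kappa_c}\frac{[\tilde z_\eta,\,\cdot\,]}{\kappa-\kappa_c}.$$
This derivation of $\widetilde U$ lowers degrees by at least $l-c_0$. For $l>c_0+2n$, the series $\alpha_\eta=\exp\delta_\eta$ is an automorphism of the completion of $\bigcup_a\widetilde U_{\le a}$ for the degree filtration. That completion acts on every module in $\mathcal C_n$.

For $u\in t^{-n}\mathfrak g[[t]]$, the element $\alpha_\eta(u)-u$ has negative degree. So twisting by $\alpha_\eta$ does not change the action of such $u$ on $G_n$-invariant vectors. It follows that twisting carries quotients of $\mathrm{Ind}\,W$ to quotients of $\mathrm{Ind}\,W$.

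Objects of $\mathcal C_n$ are iterated extensions of modules generated by a $G_n$-invariant vector. Similarly, $(J,\psi)$-integrable modules are iterated extensions of modules generated by a $(J,\psi)$-eigenvector. So twisting is an exact autoequivalence of $\mathcal C_n$ that preserves the subcategory of $(J,\psi)$-integrable modules. It therefore commutes with $\mathrm{Av}_J$.

It remains to compute the effect on the central character. Suppose $o'-o=\nabla_o\eta$, where the left side lies in $\mathfrak c((t))dt$. Then pairing with $\eta$ annihilates $\nabla_o(\mathfrak h^{>0}((t)))$. So $\eta$ is the gradient at $o$ of the gauge invariant extension of $z_\eta$. The Drinfeld–Sokolov Hamiltonian field of $z_\eta$ at $o$ is thus $\pm\nabla_o\eta$. After rescaling $\delta_\eta$ by a fixed constant, the linear term of $\alpha_\eta$ moves $o$ to $o'$.

The higher terms lower degrees by at least $2(l-c_0)$, and central elements of negative degree kill $M$. Hence the twisted module has central character congruent to $o'$ modulo $t^{2l-c_1}$, with $c_1$ fixed.

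If $o'\equiv o$ modulo $t^k$, Lemma 3.1.1 provides $\eta$ with $l=k-c$. One twist improves $k$ to $2k-2c-c_1$. For $k$ large we may iterate. The composite automorphisms converge for the degree filtration, and their limit has all the properties above. The twist of $M$ by this limit is the required module. ∎

### 4.2. Whittaker modules at one bundle

Let $D=\sum_{x\in\Sigma}n_x\,x$ with all $n_x\ge1$ and $\deg\omega_X(D)>0$. Let $\mathcal W_x$ be the module induced from $(\mathrm{Lie}\,J_{n_x},\psi)$, and put $\mathcal W=\bigotimes\mathcal W_x$, with generator $v$.

Let $E$ be the $G^{\rm ad}$-bundle induced from $\omega_X(D)$ by $\rho^\vee$. Trivialize it at $x$ by $t^{-n_x}dt$. Then $\mathrm{ad}\,E=\bigoplus_i\mathfrak g_i\otimes\omega_X(D)^i$.

Let $\mathfrak B_D$ be the ring of functions on the space of opers on $X-\Sigma$ lying in $\mathrm{Op}_x^{\le n_x}$ at each $x$. This is an affine space over
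$$\mathrm{Hit}_D=\bigoplus_iH^0(X,\omega_X(D)^{d_i}).$$

**4.2.1. Lemma.** *$H_*(\mathfrak a_E,\mathcal W)$ is concentrated in one degree, and is free of rank one over $\mathfrak B_D$.*

*Proof.* We use a variant of the Kazhdan filtration [Ko]. Put
$$\mathfrak l=\bigoplus\mathfrak g(F_x),\qquad \mathfrak j=\bigoplus\mathrm{Lie}\,J_{n_x},\qquad \mathfrak a=\mathfrak a_E.$$
These are graded by height, and the splittings of the central extension respect the grading. Let $\mathfrak n\subset\mathfrak b$ be the parts of $\mathfrak g$ of positive and nonnegative height. Since $\omega_X(D)$ has positive degree,
$$\mathfrak u:=\mathfrak a\cap\mathfrak j=H^0(X,\mathfrak n_E),\qquad T^*=H^0(X,\mathfrak b_E\otimes\omega_X(D)),$$
where $T=\mathfrak l/(\mathfrak a+\mathfrak j)$. In particular, $T$ has only heights $\le0$.

The sum $f_G$ of the negative simple root vectors is a global section of $\mathrm{ad}\,E\otimes\omega_X(D)$. The residue pairing with $f_G$ vanishes on $\mathfrak a$ and equals $\psi$ on $\mathfrak j$. So $\psi(\mathfrak u)=0$.

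Choose graded complements, so that $\mathfrak a=\mathfrak a'\oplus\mathfrak u$ and $\mathfrak l=\mathfrak a'\oplus T\oplus\mathfrak j$. Then $\mathcal W$ has a basis of vectors $a\mu v$, with $a$ and $\mu$ ordered monomials in $\mathfrak a'$ and $T$. Define a filtration $\mathcal F$ by giving this vector degree
$$\mathrm{length}(\mu)-\mathrm{ht}(\mu)-\mathrm{ht}(a).$$

The character $\psi$ is nonzero only in height one. So a product of $p$ elements of total height $i$, applied to $v$, is a combination of vectors $a\mu v$ of degree at most $p-i-\mathrm{length}(a)$. Apply this to $u\mu v=[u,\mu]v$ for $u\in\mathfrak u$. Only terms with $a=1$ survive in top degree. They are given by the Poisson bracket $\{u,\mu\}$ restricted to $f_G+T^*$. By the PBW theorem, an element of $\mathfrak a$ of height $i$ maps $\mathcal F_d$ to $\mathcal F_{d-i}$, and
$$\mathrm{gr}^{\mathcal F}\mathcal W\cong\mathrm{Ind}_{\mathfrak u}^{\mathfrak a}\,\mathcal O(f_G+T^*).$$

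Extend $\mathcal F$ to the Chevalley complex by grading $\Lambda\mathfrak a$ by minus the height. By Shapiro's lemma, the associated graded complex has homology $H_*(\mathfrak u,\mathcal O(f_G+T^*))$. Kostant's theorem gives
$$f_G+T^*\cong\exp(\mathfrak u)\times\mathrm{Hit}_D.$$
So this homology is $\mathcal O(\mathrm{Hit}_D)$, placed in homological degree $\dim\mathfrak u$.

The filtration is exhaustive but not bounded below, so we check convergence. Filter the subcomplex $\mathcal F_d$ by the length of $\mu$. This second filtration is bounded below. The homology of its graded pieces is a subquotient of the part of $\Lambda\mathfrak u\otimes\mathrm{Sym}\,T$ of degree at most $d$. That part is zero for $d\ll0$, because $\mathfrak u$ is finite-dimensional and $T$ has positive degrees. Thus $\mathcal F_d$ is acyclic for $d\ll0$, and
$$\mathrm{gr}\,H_*(\mathfrak a,\mathcal W)\cong\mathcal O(\mathrm{Hit}_D).$$

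Central elements act on the graded module by their symbols. Choose central elements whose symbols are coordinates on $\mathrm{Hit}_D$. The homology is then free of rank one over the polynomial ring that they generate. The whole center acts through $\mathfrak B_D$, by §2.2.1 and §2.2.2. So $\mathfrak B_D$ surjects onto this polynomial ring. Both are polynomial rings in $\dim\mathrm{Hit}_D$ variables, so the surjection is an isomorphism. ∎

### 4.3. Non-vanishing

**4.3.1. Theorem.** *Let $o\in\mathrm{Op}(X-\Sigma)$. For each $x\in\Sigma$, let $M_x$ be a generic module with central character $o|_{F_x}$. Then $\Delta(\bigotimes M_x)\ne0$, provided $\#\Sigma\ge3$.*

*Proof.* Suppose the localization vanishes. Then it vanishes on the neutral component of the stack of $G^{\rm ad}$-bundles. The Hecke property for $G^{\rm ad}$ shows that it vanishes on all components. It therefore still vanishes after we translate each $M_x$ by $G^{\rm ad}(F_x)$ and average.

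By genericity, we obtain nonzero bounded complexes $M_x'$ whose cohomology modules are $(J_{n_x},\psi)$-integrable with central character $o|_{F_x}$. In particular, $o$ is a point of $\mathrm{Spec}\,\mathfrak B_D$. For the bundle $E$ of §4.2 we have
$$H_*\Big(\mathfrak a_E,\bigotimes M_x'\Big)=0.$$

Let $L_x$ be the top nonzero cohomology module of $M'_x$. Then $H_*(\mathfrak a_E,\bigotimes L_x)=0$. Otherwise its lowest nonzero homology group would survive in the spectral sequence for $\bigotimes M'_x$.

Now let $\mathcal W_x(o)$ be the derived fiber of $\mathcal W_x$ at $o$ over the polynomial ring $\mathcal O(\mathrm{Op}_x^{\le n_x})$. It is a bounded above complex. Its cohomology modules are $(J_{n_x},\psi)$-integrable with central character $o|_{F_x}$. By §2.3.2 they are summands of direct sums of copies of $L_x$. Hence
$$H_*\Big(\mathfrak a_E,\bigotimes\mathcal W_x(o)\Big)=0.$$
But by Lemma 4.2.1, the lowest homology group of this complex is the fiber of $\mathfrak B_D$ at $o$, which is $\mathbb C$. This is a contradiction. ∎

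## 5. Proofs of the main theorems and examples

We now combine §3 and §4. We then check genericity for the generalized Kloosterman data.

### 5.1. Proof of Theorem B

Write $M_x$ as a quotient of $\mathrm{Ind}\,W_x$. By Theorem C, $\sigma'$ underlies an oper $o'$ on some $U-Y$ that is as close as we like to $o_x$ at each $x\in S$. Enlarge $Y$ so that $\#Y\ge2$.

By Proposition 4.1.1, $\mathrm{Ind}\,W_x$ has a generic quotient $M_x'$ with central character $o'|_{F_x}$. At $y\in Y$ the connection $\sigma'$ is nonsingular. So $o'|_{F_y}$ lies in some $\mathrm{Op}^{\lambda_y}$, and $\mathbb V^{\lambda_y}(o')$ is generic by §2.3.3. Put
$$\mathcal A'=\Delta\Big(\bigotimes_{x\in S}M_x'\otimes\bigotimes_{y\in Y}\mathbb V^{\lambda_y}(o')\Big).\tag{5.1}$$
The modules at $Y$ are $G(\mathcal O_y)$-integrable, so $\mathcal A'$ is an object of $\mathcal D$. It is nonzero by Theorem 4.3.1. By §2.2.2 it has eigenvalue $\sigma'$ over $U-Y$. ∎

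### 5.2. Proof of Theorem A

Choose nonzero $W_x$ such that $\Delta(\bigotimes\mathrm{Ind}\,W_x)$ lies in the block $\mathcal D_\Omega$. This is possible because tensoring one $W_x$ with algebraic representations of $K_x$ changes the action of $Z_0$ by an arbitrary character.

At the open point $E$ of Definition 2.1.1 we have
$$\bigoplus_x\mathfrak g(F_x)=\mathfrak a_E\oplus\mathrm{Lie}\,K_S.$$
So the coinvariants at $E$ form the finite-dimensional space $\bigotimes W_x$. It has a nonzero quotient on which the centers act through some $o\in\mathrm{Op}(U)$.

Let $M_x$ be the largest quotient of $\mathrm{Ind}\,W_x$ with central character $o|_{F_x}$. Then $\Delta(\bigotimes M_x)$ is a nonzero object of $\mathcal D_\Omega$ with eigenvalue $o$. By Lemma 2.1.2, the connection underlying $o$ is $\sigma$.

This localization is a nonzero sum of shifts of $\mathcal A$. Since the datum is generic and $\Delta$ commutes with averaging, each $M_x$ is generic. The formal types of $\sigma'$ are those of $o$. So §5.1 applies and gives the nonzero eigensheaf (5.1).

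It remains to identify the block of $\mathcal A'$. The group $Z_0$ acts on $M'_x$ as it does on $M_x$, and on $\mathbb V^{\lambda_y}$ through $\lambda_y$. So the block of $\mathcal A'$ differs from $\Omega$ by the restriction of $\sum_y\lambda_y$ to $Z_0$.

The oper bundles of $o$ and $o'$ have the same degree. Their lattices at $S$ correspond under the given identifications, by the last congruence in Theorem C. The nonsingular extension of $\sigma'$ differs from the oper bundle of $o'$ by $t^{\lambda_y}$ at each $y$. Hence
$$\sum_y\lambda_y=\pm d(\sigma,\sigma')\quad\text{in }\pi_1(\widehat G).$$
By hypothesis this character is trivial on $Z_0$, so $\mathcal A'\in\mathcal D_\Omega$. Lemma 2.1.2 gives $\sigma'\cong\sigma$. ∎

### 5.3. Generalized Kloosterman data

Consider the data of [Y, §5.3] for split $G$ on $\mathbb P^1-\{0,\infty\}$, with the exponential D-module in place of the Artin–Schreier sheaf. They are rigid, by the same argument as in the $\ell$-adic case. Let $s$ be the coordinate at $\infty$. Up to conjugation they have the following form [RLYG].

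For a suitable integer $m$, give $\mathfrak g_is^k$ the level $i/m+k$. The group $K_0$ is the parahoric subgroup of levels $\le0$, with an arbitrary character D-module. The group $K_\infty$ consists of the levels $>0$. Its character is a stable functional $\phi$ on the part of level $1/m$.

By the existence of Kostant sections for these gradings [P], we may assume that $\phi$ lies in the Kostant slice. On $N_G(F_\infty)\cap K_\infty$ it is then the sum of the constant terms of the simple root coordinates $u_i$. Define a character of $N_G(F_S)$ by
$$\psi(u)=\sum_{x\in S}\sum_i\mathrm{Res}_x\big(u_i\,ds/s\big).$$
It is trivial on $N_G(\mathbb C[s,s^{-1}])$, and it agrees with the character of the datum on $N_G(F_S)\cap K_S$. Each affine root space lies in exactly one of $K_0$ and $K_\infty$, so
$$N_G(F_S)=N_G(\mathbb C[s,s^{-1}])\cdot\big(N_G(F_S)\cap K_S\big).$$

The restriction of $\mathcal A$ to $N_G(F_S)$ is therefore the character D-module of $\psi$. Its $\psi$-average over each compact open subgroup of $N_G(F_S)$ is nonzero. For large $n$, averaging over the $n$-th adolescent Whittaker group is such an average, because the part of that group in the opposite Borel subgroup fixes $\mathcal A$. So the datum is generic.

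Here $Z_0=1$. By Theorem A, the eigenvalue is physically rigid for every stable $\phi$ and every character at $0$; compare [Yi] and [CY].
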